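\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}}{\hfill$\blacksquare$\par\medskip}
\newcommand{\pbDef}[3]{\begin{center}\fbox{\begin{minipage}{0.94\textwidth}
\textsc{#1}\\[4pt]\begin{tabular}{p{0.1\textwidth}p{0.82\textwidth}}
Input: & #2\\ Output: & #3\end{tabular}\end{minipage}}\end{center}}
\DeclareMathOperator{\cl}{cl}

\title{Colouring Matroid Intersections by Deferred Acceptance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many scheduling and allocation tasks ask for a partition of a set into few classes, each independent in $k$ given matroids. Suppose that the $i$-th matroid alone needs $\chi_i$ classes, and let $\chi_{\max}=\max_i\chi_i$. To our knowledge, the best bound achieved in polynomial time for arbitrary matroids has been $(k^2-k)\chi_{\max}$ classes, while a non-constructive argument gives $(2k-1)\chi_{\max}$.

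We close the gap between quadratic and linear dependence on $k$. We give a deterministic polynomial-time algorithm that uses at most $(4k-2)\chi_{\max}$ classes, and is therefore a $(4k-2)$-approximation. It rests on the edge duplication technique from stable and popular matchings: every option is replaced by parallel copies, which the two sides of a market rank in opposite orders. The algorithm also handles colour lists and matchoids. With slightly more colours it works online, with a constant amortised number of recolourings.

We complement the algorithm with a spectral proof that $\chi_1+\dots+\chi_k$ colours always suffice, even from lists. This lowers the existential factor from $2k-1$ to $k$. For infinitely many $k$, no factor below $k-1$ is possible.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Suppose that a set of jobs must be split into rounds, and that the jobs of each round must obey several independent rules. When each rule is a matroid, this is the problem of \emph{colouring a matroid intersection}. It contains edge colouring of bipartite graphs, packing of arborescences, and the setting of Rota's basis conjecture.

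A single matroid can be coloured optimally in polynomial time \cite{edmonds}. For $k$ matroids, the largest individual chromatic number $\chi_{\max}$ is thus a computable lower bound, and it is natural to ask how much is lost by imposing all the rules at once. For partition matroids the answer is simple. An element conflicts with at most $\sum_i(\chi_i-1)$ others, so greedy colouring needs at most $k\chi_{\max}$ colours. In a general matroid, an element may be blocked by many different sets of other elements, and this argument breaks down.

Two questions have remained. Aharoni, Berger, Guo and Kotlar \cite{abgk} proved by topological methods that $(2k-1)\chi_{\max}$ colours suffice, but the algorithm of Arndt, Moseley, Pruhs, Swamy and Zlatin \cite{ampsz} needs $(k^2-k)\chi_{\max}$. Can $O(k)\chi_{\max}$ colours be achieved in polynomial time? Furthermore, two matroids never need more than $\chi_1+\chi_2$ colours \cite{ab,bg}. Do $k$ matroids ever need more than $\chi_1+\dots+\chi_k$?

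\subsection{Our contributions}

We answer both questions. First, we show that
\[
4\sum_{i=1}^k\chi_i-2\min_i\chi_i\ \le\ (4k-2)\chi_{\max}
\]
colours can be achieved by a deterministic algorithm with independence oracles. Its running time is polynomial in the number of elements and in $k$. This improves on \cite{ampsz} for every $k\ge5$; for $k\le4$, the guarantee of \cite{ampsz} in terms of $\chi_{\max}$ remains better. If we allow $1+\varepsilon$ times as many colours, then the algorithm makes only $O(1+1/\varepsilon)$ proposals per element--colour pair. It can then also be run online, assigning a colour to each element $O(1+1/\varepsilon)$ times on average.

On the technical side, we use edge duplication in the form developed by Cs\'aji and Glitzner \cite{cg} for popular matchings. They create parallel copies of every edge, let the two sides rank the copies in roughly opposite orders, run deferred acceptance, and project the outcome back. Their copies also encode thresholds, below which an improvement does not count. We treat colouring as a market in which elements propose to colours. Elements prefer copies of low level, colours prefer copies of high level, and a proposal succeeds only if it beats the copies it would displace by a factor of two. In our setting there is no bound on the levels in advance. The heart of the analysis is that the levels cannot grow far, so every element must eventually be accepted.

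Second, we prove that $\sum_i\chi_i$ colours always suffice, also for list colouring. This proof uses a different, spectral argument and does not give an efficient algorithm. Both results are proved for a more general transversal problem, for which the threshold in the second result is exactly optimal.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} reviews earlier work, fixes notation and reduces colouring to the transversal problem. Section~\ref{sec:algo} presents and analyses the algorithm. Section~\ref{sec:exist} proves the existence theorem, and Section~\ref{sec:conclusion} lists the questions that remain.

\section{Preliminaries}\label{sec:prelim}

\subsection{Related work}

For one matroid, the chromatic number was determined by Edmonds \cite{edmonds}, and Seymour \cite{seymour} showed that lists make no difference. For two matroids, Aharoni and Berger \cite{ab} proved the bound $2\chi_{\max}$, which Berger and Guo \cite{bg} sharpened to $\chi_1+\chi_2$. For $k$ matroids, Aharoni et al.\ \cite{abgk} bounded the list chromatic number by $(2k-1)\chi_{\max}$, and also by $k$ times the chromatic number of the intersection. Corollary~\ref{cor:exist} below implies both of their bounds.

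Finding an optimal colouring requires exponentially many oracle calls already for two matroids \cite{bs}. One line of approximation algorithms replaces the matroids by partition matroids \cite{bsy,imp}. This works for several classes, but it cannot be done with constant loss in general \cite{akko,lmp}. When all matroids but one are partition matroids, $1+\sum_i(\chi_i-1)$ colours can be achieved efficiently \cite{ampz}. The bound $(k^2-k)\chi_{\max}$ of \cite{ampsz} was the first algorithmic one for arbitrary matroids whose factor depends only on $k$. For independent transversals in graphs, Haxell \cite{haxell} proved the optimal threshold, and Graf and Haxell \cite{gh} gave a nearly matching algorithm for bounded degree.

Stable matchings entered colouring theory with Galvin's theorem \cite{galvin}. Promoting rejected agents to higher levels goes back to Kir\'aly \cite{kiraly} and Kavitha \cite{kavitha}. Yokoi \cite{yokoi} expressed promotion through parallel copies, and Cs\'aji and Glitzner \cite{cg} combined and extended these schemes. Auction algorithms have also been studied for the intersection of two matroids \cite{hk}. Stable solutions exist for two ordered matroids \cite{fleiner}, but not for three \cite{gjs}, so we cannot simply compute one on the copies. Instead, we use an exchange rule with a multiplicative margin that is known from buyback and streaming algorithms \cite{ashwin,ck}. Our analysis of this rule, through the spans of all elements above a given weight, is in the style of Garg, Jordan and Svensson \cite{gjs}. Kawase and Iwasaki \cite{ki} previously placed online packing rules inside deferred acceptance to obtain approximately stable matchings.

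The use of Laplacian eigenvalues to find transversals is due to Aharoni, Berger and Meshulam \cite{abm}, who treated flag complexes. Our Lemma~\ref{lem:infeasible} joins two known ideas. The Laplacian spectrum of a matroid complex is governed by its flats \cite{krs}, and spectral gaps behave well under intersections of complexes \cite{lew}. We prove everything we need from these works directly.

\subsection{Formal definitions}

All matroids are finite and loopless, and are accessed through independence oracles. We write $r_i$ and $\cl_i$ for the rank function and the closure operator of a matroid $M_i$. If $X$ is independent and $X+v$ is not, then $X+v$ contains a unique circuit. This circuit contains $v$, and deleting any of its elements from $X+v$ leaves an independent set. The \emph{chromatic number} $\chi(M)$ is the least number of independent sets that cover the ground set of $M$.

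\paragraph{Matroid systems.}
A \emph{matroid system} on a finite set $\Omega$ is a nonempty finite family of matroids $M_i$ on nonempty subsets $\Omega_i\subseteq\Omega$, together with integers $\chi_i\ge\chi(M_i)$. The only property of these integers that we use is
\begin{equation}\label{eq:density}
|X|\le\chi_i\,r_i(X)\qquad\text{for all }X\subseteq\Omega_i .
\end{equation}
A set $X\subseteq\Omega$ is \emph{feasible} if $X\cap\Omega_i$ is independent in $M_i$ for every $i$. We use the parameters
\[
s=\max_{v\in\Omega}\ \sum_{i:\,v\in\Omega_i}\chi_i,\qquad
c=\min_i\chi_i,\qquad
k=\max_{v\in\Omega}\,|\{i:v\in\Omega_i\}|.
\]
Note that $s\ge c\ge1$. Such a system is also called a \emph{$k$-matchoid}. For an intersection of $k$ matroids, every $\Omega_i$ equals $\Omega$, and $s=\chi_1+\dots+\chi_k$.

\paragraph{Colourings.}
A colouring of $\Omega$ is \emph{proper} if all of its colour classes are feasible. Given a list $L(e)$ of colours for each element $e$, an \emph{$L$-colouring} is a proper colouring in which every $e$ receives a colour from $L(e)$.

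\paragraph{Transversals.}
Suppose that $\Omega$ is partitioned into \emph{blocks} $V_1,\dots,V_n$. In this context we call the members of $\Omega$ \emph{points}. A \emph{transversal} is a set with exactly one point in each block.

\subsection{Problem statements and observations}

We are interested in the following two problems.

\pbDef{Matroid Intersection Colouring}
{Matroids $M_1,\dots,M_k$ on a common ground set $E$.}
{A proper colouring of $E$ with as few colours as possible.}

\pbDef{Feasible Transversal}
{A matroid system on $\Omega$ and a partition of $\Omega$ into blocks $V_1,\dots,V_n$.}
{A feasible transversal.}

A first round of duplication turns list colouring into the second problem.

\begin{prop}\label{prop:reduce}
Given a matroid system on $E$ and nonempty lists $L(e)$, one can construct an instance of \textsc{Feasible Transversal} with the same parameters $s,c,k$ and with one block of size $|L(e)|$ for each $e\in E$, whose feasible transversals correspond to the $L$-colourings.
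\end{prop}
\begin{proof}
The block of $e$ consists of the points $(e,j)$ with $j\in L(e)$. Consider a matroid $M_i$ on $E_i\subseteq E$ and a colour $j$. If there are points $(e,j)$ with $e\in E_i$, we place on them the corresponding restriction of $M_i$, with the same integer $\chi_i$. A point $(e,j)$ lies in exactly one new matroid for each old matroid containing $e$, so the parameters do not change. A transversal chooses a colour for every element. It is feasible exactly when every colour class is feasible.
\end{proof}

The following standard example shows what can be hoped for.

\begin{example}\label{ex:plane}
Let $E$ be the point set of an affine plane of order $q$. For each of its $k=q+1$ parallel classes, take the partition matroid that allows at most one point from each line of the class. Each of these matroids has chromatic number $q$. Any two points lie on a common line, so a proper colouring needs
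\[
q^2=(k-1)\chi_{\max}=\sum_i\chi_i-(k-1)
\]
colours. Thus any bound in terms of $\chi_{\max}$ must grow linearly with $k$.
\end{example}

\section{Computing colourings with few colours}\label{sec:algo}

\subsection{Approximation algorithm}

Let $I$ be an instance of \textsc{Feasible Transversal}, and put
\[
N_0=4s-2c.
\]
We assume that every block has exactly $N\ge N_0$ points. Surplus points can be deleted, since this preserves \eqref{eq:density}; we keep the original values of $s$ and $c$. In outline, the algorithm has three steps.

\begin{enumerate}
\item Replace each point $v$ by parallel copies $v^1,v^2,v^3,\dots$, and call $\ell$ the \emph{level} of $v^\ell$. Blocks prefer lower levels and matroids prefer higher levels.
\item Run deferred acceptance on the copies, with the blocks proposing. A proposal is accepted only if its level is at least twice the total level of what it would displace.
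\item When every block has a copy that is held, output the underlying points.
\end{enumerate}

We now give the details. Copies are generated only when needed. A block with points $v_1,\dots,v_N$ has the preference list
\[
v_1^1\succ\dots\succ v_N^1\ \succ\ v_1^2\succ\dots\succ v_N^2\ \succ\ v_1^3\succ\cdots .
\]
The algorithm maintains a set $T$ of \emph{held} copies, which is initially empty and has at most one copy from each block. When we speak of independence, we identify the copies in $T$ with their underlying points. A block is \emph{free} if it has no copy in $T$.

As long as there is a free block, any such block proposes the first copy $v^\ell$ on its list that it has not proposed before. The proposal is handled as follows.

\begin{itemize}
\item For each $i$ with $v\in\Omega_i$, test whether $(T\cap\Omega_i)+v$ is independent in $M_i$. If it is, set $p_i=0$. Otherwise, let $C_i$ be its unique circuit, let $u_i$ be a held copy of minimum level in $C_i-v$, and let $p_i$ be the level of $u_i$.
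\item Let $p=\sum_{i:\,v\in\Omega_i}p_i$. If $\ell<2p$, then $v^\ell$ is \emph{refused}.
\item If $\ell\ge2p$, then $v^\ell$ is \emph{accepted}. It is added to $T$, and all the copies $u_i$ are \emph{evicted} from $T$. Their blocks become free.
\end{itemize}

The set $C_i-v$ is nonempty because $M_i$ has no loops. The copies $u_i$ need not be distinct. To find $u_i$, sort $T\cap\Omega_i$ by decreasing level, and use binary search to find the shortest prefix that spans $v$. The last copy of that prefix is a valid choice. Hence one proposal takes polynomial time and $O(k\log(n+1))$ oracle calls.

To illustrate the role of the levels, ignore the block sizes for a moment. Take the blocks $\{a,a'\}$ and $\{b\}$, where the only constraint is that $a$ and $b$ are parallel. If $a^1$ is proposed first, it is accepted. Then $b^1$ is refused, and the second block has tried all of its points. It continues with $b^2$, which evicts $a^1$. The first block now proposes its next copy $(a')^1$, and the algorithm ends with the transversal $\{a',b\}$.

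\begin{theorem}\label{thm:algo}
If every block has $N\ge N_0$ points, then the following hold for any order in which the free blocks propose.
\begin{itemize}
\item The algorithm stops after at most $n^2N$ proposals and outputs a feasible transversal.
\item If $N\ge(1+\varepsilon)N_0$ for some $\varepsilon>0$, then it makes at most $(1+1/\varepsilon)nN$ proposals, and accepts at most $2(1+1/\varepsilon)n$ of them.
\end{itemize}
\end{theorem}

\begin{proof}
We first check that the held copies always form a partial solution.

\begin{claim}\label{cl:feasible}
The set $T$ is always feasible and has at most one copy from each block.
\end{claim}
\begin{claimproof}
Only free blocks propose, which gives the second statement. Suppose that $T$ is feasible and that $v^\ell$ is accepted. If adding $v$ creates a circuit in $M_i$, then this circuit is unique and is destroyed by evicting $u_i$. The other evictions preserve independence.
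\end{claimproof}

Let $w(T)$ denote the sum of the levels of the held copies. The rest of the proof compares $w(T)$ with a record of all copies that have ever been accepted. For each matroid $M_i$ and each integer $\theta\ge1$, define
\[
F_i^\theta=\cl_i\bigl(\{v\in\Omega_i:\ \text{some $v^\ell$ with $\ell\ge\theta$ has been accepted so far}\}\bigr).
\]
Evicted copies still count in this definition. Therefore each $F_i^\theta$ only grows over time, and $F_i^1\supseteq F_i^2\supseteq\cdots$. At any moment, all but finitely many of these sets are empty. For $v\in\Omega_i$, let $t_i(v)$ be the number of levels $\theta$ with $v\in F_i^\theta$, and set
\[
t(v)=\sum_{i:\,v\in\Omega_i}t_i(v),\qquad
R=\sum_i\chi_i\sum_{\theta\ge1}r_i(F_i^\theta).
\]

When $v^\ell$ is proposed and $p_i>0$, the copies in $C_i-v$ have all been accepted, have level at least $p_i$, and span $v$. So at that moment
\begin{equation}\label{eq:spanned}
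v\in F_i^\theta\qquad\text{for all }1\le\theta\le p_i.
\end{equation}
This also holds, vacuously, when $p_i=0$.

\begin{claim}\label{cl:record}
At every moment, $R\le(2s-c)\,w(T)$.
\end{claim}
\begin{claimproof}
Initially both sides are zero, and a refusal changes neither. Suppose that $v^\ell$ is accepted, so $\ell\ge2p$. The evicted copies have total level at most $p$, so $w(T)$ increases by at least $\ell-p$.

The set $F_i^\theta$ can change only if $v\in\Omega_i$ and $\theta\le\ell$. By \eqref{eq:spanned}, it does not change for $\theta\le p_i$. Each change raises its rank by one. Hence $R$ increases by at most
\[
\sum_{i:\,v\in\Omega_i}\chi_i(\ell-p_i)\le s\ell-cp.
\]
The claim follows, because
\[
(2s-c)(\ell-p)-(s\ell-cp)=(s-c)(\ell-2p)\ge0.
\]
\end{claimproof}

\begin{claim}\label{cl:lost}
If $v^\ell$ has been refused or evicted, then $\ell\le2t(v)$ from then on.
\end{claim}
\begin{claimproof}
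If $v^\ell$ was refused, then \eqref{eq:spanned} gives $t(v)\ge p>\ell/2$ at that moment. If it was evicted, then it had been accepted and $v\in\Omega_i$ for some $i$. Thus $v\in F_i^\ell$ and $t(v)\ge\ell$. In both cases, $t(v)$ never decreases afterwards.
\end{claimproof}

For a block $V_b$, let $\ell_b$ be the level of the first copy on its list that has been neither refused nor evicted. This is the block's held copy if it has one, and its next proposal otherwise. Let $\Lambda=\sum_{b=1}^n\ell_b$. Then $\Lambda\ge n$, and
\begin{equation}\label{eq:weight}
w(T)=\Lambda-\sum_{b:\,V_b\text{ is free}}\ell_b.
\end{equation}

\begin{claim}\label{cl:main}
At every moment, $N(\Lambda-n)\le N_0\,w(T)$.
\end{claim}
\begin{claimproof}
If $\ell_b\ge2$, then all $N$ copies of level $\ell_b-1$ in the block $V_b$ have been refused or evicted. By Claim~\ref{cl:lost}, we have $\ell_b-1\le2t(v)$ for every $v\in V_b$. This is trivially true for $\ell_b=1$ as well. Summing over all points, and then applying \eqref{eq:density} and Claim~\ref{cl:record}, we get
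\[
N(\Lambda-n)\le2\sum_{v\in\Omega}t(v)
=2\sum_i\sum_{\theta\ge1}|F_i^\theta|
\le2R\le(4s-2c)\,w(T).
\]
\end{claimproof}

We can now bound the levels. Let $V_b$ be a free block at any moment. By Claim~\ref{cl:main} and \eqref{eq:weight},
\[
N_0(\Lambda-n)\le N(\Lambda-n)\le N_0(\Lambda-\ell_b),
\]
so $\ell_b\le n$. Hence no copy of level above $n$ is ever proposed. Each copy is proposed at most once, so the algorithm stops after at most $n^2N$ proposals. It stops only when no block is free, and by Claim~\ref{cl:feasible} its output is then a feasible transversal.

Finally, suppose that $N\ge(1+\varepsilon)N_0$. Claim~\ref{cl:main} gives $N(\Lambda-n)\le N_0\Lambda$, and therefore
\[
\Lambda\le\frac{N}{N-N_0}\,n\le\Bigl(1+\frac1\varepsilon\Bigr)n.
\]
The block $V_b$ has made at most $N\ell_b$ proposals, so the total is at most $N\Lambda$. Every acceptance raises $w(T)$ by at least $\ell-p\ge\ell/2\ge1/2$. Thus there are at most $2w(T)\le2\Lambda$ acceptances.
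\end{proof}

\subsection{Consequences for colouring}

Together with Proposition~\ref{prop:reduce}, the theorem answers our first question.

\begin{corollary}\label{cor:algo}
Let $M_1,\dots,M_k$ be matroids on $E$ with chromatic numbers $\chi_1,\dots,\chi_k$. Given lists of size at least $4\sum_i\chi_i-2\min_i\chi_i$, an $L$-colouring can be found in deterministic polynomial time. In particular, \textsc{Matroid Intersection Colouring} has a $(4k-2)$-approximation algorithm, and so does the colouring problem for $k$-matchoids.
\end{corollary}
\begin{proof}
The first statement is Theorem~\ref{thm:algo}, applied to the instance of Proposition~\ref{prop:reduce}. For the second, compute $\chi_{\max}$ by matroid partitioning \cite{edmonds}, and use it as the integer $\chi_i$ for every matroid. Then $s=k\chi_{\max}$ and $c=\chi_{\max}$, so a common list of $(4k-2)\chi_{\max}$ colours suffices. Every proper colouring needs at least $\chi_{\max}$ colours.
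\end{proof}

Since the order of the proposals is arbitrary, the elements need not be known in advance.

\begin{corollary}\label{cor:online}
Suppose that the elements of a $k$-matchoid arrive one at a time, and that all of its matroids have chromatic number at most a given integer $\chi$. For any $\varepsilon>0$, a proper colouring with $\lceil(1+\varepsilon)(4k-2)\chi\rceil$ colours can be maintained with at most $2(1+1/\varepsilon)n$ colour assignments during the first $n$ arrivals, for every $n$.
\end{corollary}
\begin{proof}
When an element arrives, add its block and continue the algorithm until no block is free. The first $n$ arrivals produce a valid execution on the instance restricted to those $n$ elements. Every colour assignment is an acceptance, so Theorem~\ref{thm:algo} applies.
\end{proof}

\section{Existence of colourings with $\chi_1+\dots+\chi_k$ colours}\label{sec:exist}

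We now show that, if efficiency is not required, blocks of size $s$ are enough.

\begin{theorem}\label{thm:exist}
If every block has at least $s$ points, then there is a feasible transversal.
\end{theorem}

\begin{corollary}\label{cor:exist}
The intersection of matroids $M_1,\dots,M_k$ has an $L$-colouring whenever all lists have size at least $\chi(M_1)+\dots+\chi(M_k)$.
\end{corollary}

The corollary is immediate from the theorem and Proposition~\ref{prop:reduce}. To prove the theorem, we show that low-dimensional cycles of feasible sets can be filled in with feasible sets.

\subsection{Filling cycles}

We work in the exterior algebra of $\mathbb R^\Omega$. Fix an order on $\Omega$. For a set $\sigma=\{v_1<\dots<v_d\}$, write $e_\sigma=e_{v_1}\wedge\dots\wedge e_{v_d}$, with $e_\emptyset=1$. These vectors form an orthonormal basis, and $\phi(\sigma)$ denotes the coefficient of $e_\sigma$ in $\phi$.

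For $U\subseteq\Omega$, let
\[
\delta_U\phi=\Bigl(\sum_{v\in U}e_v\Bigr)\wedge\phi,
\]
and let $\partial_U$ be the adjoint of $\delta_U$. Then $\partial_U$ is the antiderivation that sends $e_v$ to $1$ for $v\in U$, and to $0$ otherwise. The product rule gives $\partial_U\delta_U+\delta_U\partial_U=|U|\cdot\mathrm{id}$, so for every $\phi$,
\begin{equation}\label{eq:pythagoras}
\|\delta_U\phi\|^2+\|\partial_U\phi\|^2=|U|\,\|\phi\|^2.
\end{equation}
We write $\partial=\partial_\Omega$ for the usual boundary operator, which satisfies $\partial^2=0$.

Let $K_d(U)$ be the span of the vectors $e_\sigma$, where $\sigma$ ranges over the feasible $d$-element subsets of $U$. On $K_d(U)$, the operators $\partial$ and $\partial_U$ agree. Subsets of feasible sets are feasible, so $\partial$ maps $K_{d+1}(U)$ into $K_d(U)$.

\begin{lemma}\label{lem:infeasible}
For every $\phi\in K_d(U)$,
\[
\sum_{\tau\text{ infeasible}}\bigl((\delta_U\phi)(\tau)\bigr)^2\le sd\,\|\phi\|^2.
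\]
\end{lemma}
\begin{proof}
Fix a matroid $M_i$, and let $\mathcal D_i$ be the family of sets $\tau\subseteq U$ of size $d+1$ for which $\tau\cap\Omega_i$ is dependent. For a flat $F$ of $M_i$, let $\phi_F$ be the part of $\phi$ supported on the sets $\sigma$ with $\cl_i(\sigma\cap\Omega_i)=F$. Thus $\phi=\sum_F\phi_F$, and the summands have disjoint supports.

Let $\tau\in\mathcal D_i$ and $F=\cl_i(\tau\cap\Omega_i)$. We have
\[
(\delta_U\phi)(\tau)=\sum_{v\in\tau}\pm\,\phi(\tau-v).
\]
If the term of $v$ is nonzero, then $\tau-v$ is feasible. In that case $v$ lies on a circuit of $M_i$ inside $\tau\cap\Omega_i$. Hence $v\in F$ and $\cl_i((\tau-v)\cap\Omega_i)=F$. So every nonzero term also occurs, with the same sign, in $(\delta_F\phi_F)(\tau)$. Conversely, every nonzero term of $(\delta_F\phi_F)(\tau)$ occurs in the sum above. Therefore
\[
(\delta_U\phi)(\tau)=(\delta_F\phi_F)(\tau).
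\]
Group the sets $\tau\in\mathcal D_i$ according to $F$. By \eqref{eq:pythagoras} and \eqref{eq:density},
\[
\sum_{\tau\in\mathcal D_i}\bigl((\delta_U\phi)(\tau)\bigr)^2
\le\sum_F\|\delta_F\phi_F\|^2
\le\sum_F|F|\,\|\phi_F\|^2
\le\sum_\sigma\chi_i\,|\sigma\cap\Omega_i|\,\phi(\sigma)^2.
\]
The last step uses that $r_i(F)=|\sigma\cap\Omega_i|$ for every $\sigma$ in the support of $\phi_F$.

Every infeasible set in the support of $\delta_U\phi$ belongs to some $\mathcal D_i$. Summing over $i$ completes the proof, since every $d$-element set $\sigma$ satisfies
\[
\sum_i\chi_i\,|\sigma\cap\Omega_i|=\sum_{v\in\sigma}\ \sum_{i:\,v\in\Omega_i}\chi_i\le sd.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fill}
Let $d\ge0$ and $|U|>sd$. If $\phi\in K_d(U)$ and $\partial\phi=0$, then $\phi=\partial\psi$ for some $\psi\in K_{d+1}(U)$.
\end{lemma}
\begin{proof}
Let $Z$ be the kernel of $\partial$ on $K_d(U)$, and let $B=\partial K_{d+1}(U)\subseteq Z$. It suffices to show that any $\phi\in Z$ orthogonal to $B$ is zero. For each feasible $\tau\subseteq U$ of size $d+1$, such a vector satisfies
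\[
(\delta_U\phi)(\tau)=\langle\phi,\partial e_\tau\rangle=0.
\]
So $\delta_U\phi$ is supported on infeasible sets. Since $\partial_U\phi=0$, equation \eqref{eq:pythagoras} and Lemma~\ref{lem:infeasible} give
\[
|U|\,\|\phi\|^2=\|\delta_U\phi\|^2\le sd\,\|\phi\|^2.
\]
As $|U|>sd$, this forces $\phi=0$.
\end{proof}

\subsection{From fillings to transversals}

The remaining step is the homological form of the topological Hall theorem \cite{ah,meshulam}. We include the short argument.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $f_J$, for $J\subseteq[n]$, be the standard basis of the exterior algebra of $\mathbb R^n$. Its boundary operator is again denoted by $\partial$. Write $V_J=\bigcup_{b\in J}V_b$.

\begin{claim}\label{cl:chainmap}
There is a linear map $z$ with $z(1)=1$ such that, for every $J\subseteq[n]$,
\[
z(f_J)\in K_{|J|}(V_J)\qquad\text{and}\qquad\partial z(f_J)=z(\partial f_J).
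\]
\end{claim}
\begin{claimproof}
Both conditions hold for $J=\emptyset$. We define $z(f_J)$ by induction on $|J|$. For nonempty $J$, the vector $\phi=z(\partial f_J)$ is already defined and lies in $K_{|J|-1}(V_J)$. By induction, $\partial\phi=z(\partial\partial f_J)=0$. Moreover,
\[
|V_J|\ge s|J|>s(|J|-1).
\]
Lemma~\ref{lem:fill} thus provides $\psi\in K_{|J|}(V_J)$ with $\partial\psi=\phi$. Set $z(f_J)=\psi$.
\end{claimproof}

Let $\pi$ be the algebra homomorphism with $\pi(e_v)=f_{\{b\}}$ for $v\in V_b$. It commutes with $\partial$, because on both algebras $\partial$ is the antiderivation that sends each generator to $1$. Also, $\pi(e_\sigma)=0$ whenever $\sigma$ has two points in the same block.

\begin{claim}\label{cl:degree}
For every $J\subseteq[n]$, we have $\pi(z(f_J))=f_J$.
\end{claim}
\begin{claimproof}
This is clear for $J=\emptyset$. For nonempty $J$, the vector $z(f_J)$ is supported on $|J|$-element subsets of $V_J$. So $\pi(z(f_J))=\lambda f_J$ for some real $\lambda$. Applying $\partial$ and using induction, we get
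\[
\lambda\,\partial f_J=\pi(z(\partial f_J))=\partial f_J.
\]
Since $\partial f_J\ne0$, it follows that $\lambda=1$.
\end{claimproof}

In particular, $\pi(z(f_{[n]}))\ne0$. Hence the support of $z(f_{[n]})$ contains a feasible $n$-element set with no two points in the same block. This set is a feasible transversal.
\end{proof}

The threshold in Theorem~\ref{thm:exist} cannot be lowered.

\begin{example}
Let $G$ be a graph of maximum degree $\Delta\ge1$. For each edge, place on its two endpoints the matroid of rank one, which has chromatic number $2$. The feasible sets are the independent sets of $G$, and $s=2\Delta$. Theorem~\ref{thm:exist} then becomes Haxell's theorem \cite{haxell} that blocks of size $2\Delta$ admit an independent transversal. Szab\'o and Tardos \cite{st} constructed, for every $\Delta$, a graph of maximum degree $\Delta$ with blocks of size $2\Delta-1$ and no independent transversal.
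\end{example}

\section{Conclusion and future work}\label{sec:conclusion}

We have shown that deferred acceptance on ranked parallel copies colours the intersection of any $k$ matroids with $(4k-2)\chi_{\max}$ colours in polynomial time. We have also shown that $\sum_i\chi_i$ colours always suffice, even from lists. By Example~\ref{ex:plane}, both bounds have the right order of growth in $k$, and the second has the right leading constant.

The main remaining question is whether the algorithmic bound can be brought down to $(1+o(1))\sum_i\chi_i$. Our algorithm loses one factor of two through its acceptance margin, and another because evicted copies stay in the record. On the existential side, we do not know whether the greedy bound $1+\sum_i(\chi_i-1)$ for partition matroids holds for all matroids. Our results also leave open the much stronger conjecture of Aharoni and Berger \cite{ab} that $\chi_{\max}+1$ colours suffice for two matroids.

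\end{document}
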